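\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Hd}{\mathcal H_{(d)}}
\newcommand{\ze}{\zeta}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}
\title[Sharp Step Size Bounds for Homotopy Methods]{Sharp Step Size Bounds for Homotopy Methods to Solve Polynomial Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a path of homogeneous polynomial systems of maximum degree $D$ and an approximate zero of the first system, we select the step sizes so that $1+18D^{1/2}L$ Newton iterations follow the zero, where $L$ is the condition length. Earlier bounds have order $D^{3/2}L$. We prove that the order $D^{1/2}L$ is optimal. On the linear homotopy between two Gaussian systems of $n$ equations of equal degree, a second certified rule makes $O(n\log^2n)$ steps on average, whatever the degree. As a consequence, an approximate zero of such a system with $N$ coefficients can be found in $O(nN\log^4(nD))$ operations on average. Unequal degrees are treated as well.
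\end{abstract}
\maketitle

\section{Introduction}

Let $\Hd$ be the space of systems $f=(f_1,\dots,f_n)$ of complex forms in $z_0,\dots,z_n$ of degrees $(d)=(d_1,\dots,d_n)$. We write $D=\max d_i$ and $N=\dim\Hd$, and we assume $n,D\ge2$.

Consider a path $(f_t)_{a\le t\le b}$ in $\Hd$ and a continuous family $\ze_t$ of nondegenerate zeros. A homotopy method follows $\ze_t$ by choosing points $a=t_0<\dots<t_k=b$ and computing
\begin{equation}\label{scheme}
x_{i+1}=N_{f_{t_{i+1}}}(x_i),
\end{equation}
where $N_f$ is the projective Newton operator. Each $x_i$ must be an approximate zero associated with $\ze_{t_i}$, and $k$ should be small.

Shub--Smale \cite{SS} bounded $k$ by means of the condition number $\mu$. Shub \cite{Shub} introduced the condition length
\[
L=\int_a^b\mu(f_t,\ze_t)\left(\|\dot f_t\|_{f_t}^2+\|\dot\ze_t\|_{\ze_t}^2\right)^{1/2}dt
\]
and proved that $O(D^{3/2}L)$ steps are enough. Dedieu--Malajovich--Shub \cite{DMS} gave an algorithm for arbitrary $C^1$ paths. Their main theorem is the bound $k\le1+0.65\,\ep^{-2}D^{3/2}L$, where $\ep\le1/20$ is a tolerance, so at best
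\[
k\le1+260\,D^{3/2}L.
\]
For arcs of great circles, the algorithm of Beltr\'an \cite{Bel,BL} has the constant $71$ and the same power of $D$.

We determine the correct power of $D$. As in \cite{DMS}, the algorithm below ends a step when the system or the zero has moved far enough. It lets the system move $D^{1/2}$ times farther, and the zero $D$ times farther. Systems and points are scaled to norm one, and the notation is that of Section~\ref{sec-def}.

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
{\sc Algorithm} {\bf Path}

{\sc Input:} $(f_t)_{t\in[a,b]}$ and $x_0$.

{\sc Output:} $a=t_0<\dots<t_k=b$ and $x_1,\dots,x_k$.

\smallskip
$i\leftarrow0$; $t_0\leftarrow a$.

{\bf Repeat}
\begin{itemize}
\item[] Put $\mu_i=\mu(f_{t_i},x_i)$ and
\[
\Phi_i(s)=\mu_i\,d_R(f_{t_i},f_s)+2D^{1/2}\mu_i\left\|Df_{t_i}(x_i)|_{x_i^\perp}^{-1}f_s(x_i)\right\|.
\]
\item[] {\bf Find} $t_{i+1}\in(t_i,b]$ such that $\Phi_i\le1/4$ on $[t_i,t_{i+1}]$, and either $\Phi_i(t_{i+1})\ge1/5$ or $t_{i+1}=b$.
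\item[] {\bf Find} $x_{i+1}$ with $d_R\big(x_{i+1},N_{f_{t_{i+1}}}(x_i)\big)\le1/(500D^{1/2}\mu_i)$.
\item[] $i\leftarrow i+1$.
\end{itemize}
{\bf Until} $t_i=b$.
\end{minipage}}
\medskip

\begin{theorem}\label{main}
Let $(f_t)_{t\in[a,b]}$ be an absolutely continuous path in $\Hd\setminus\{0\}$, and suppose that
\[
D^{1/2}\mu(f_a,x_0)\beta_0(f_a,x_0)\le1/50.
\]
\begin{enumerate}
\item The point $x_0$ is an approximate zero of $f_a$, associated with a nondegenerate zero $\ze_a$.
\item Continue $\ze_a$ as far as possible through nondegenerate zeros $\ze_t$. If this lifting has finite condition length $L$, then it reaches $t=b$, and {\bf Path} stops after
\[
k\le1+\frac{25}3\int_a^b\mu(f_t,\ze_t)\left(\|\dot f_t\|_{f_t}+2D^{1/2}\|\dot\ze_t\|_{\ze_t}\right)dt\ \le\ 1+18\,D^{1/2}L
\]
iterations.
\item Each $x_i$ is an approximate zero of $f_s$ associated with $\ze_s$, for $s=t_i$ and, if $i<k$, for all $s\in[t_i,t_{i+1}]$.
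\end{enumerate}
\end{theorem}

No choice of the steps does better, up to a universal factor.

\begin{theorem}\label{sharp}
For every $n$ and $(d)$ there are line segments $(f_t)$ in $\Hd$, with liftings $\ze_t$ of arbitrarily large finite condition length $L$, that have the following property. Let $a=t_0\le\dots\le t_k=b$ be arbitrary, let $x_0=\ze_a$, and define $x_i$ by \eqref{scheme}. If $x_k$ is an approximate zero of $f_b$, then
\[
k\ge2(D-1)^{1/2}L.
\]
\end{theorem}

To go further one has to give up the condition length. We do so for the homotopy of Beltr\'an--Pardo \cite{BP}. The \emph{random linear homotopy} is
\begin{equation}\label{line}
f_t=g\cos t+f\sin t,\qquad0\le t\le\pi/2,
\end{equation}
where $f,g$ are independent standard Gaussian systems and $\ze_0$ is a uniformly chosen zero of $g$. In the next three theorems all $d_i\ge2$, the letters $c,C$ denote positive universal constants, and
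\[
\nu=\Big(\sum_id_i\Big)^{1/2}\Big(\sum_i\frac1{d_i}\Big)^{1/2}.
\]
Thus $n\le\nu\le nD^{1/2}$, and $\nu=n$ when the degrees are equal.

The system $f_{t'}$ is proportional to $f_t+\tan(t'-t)\dot f_t$. We call the step from $t$ to $t'$ \emph{analytic} if $\ze_t$ extends to a holomorphic family of projective zeros of $f_t+\tau\dot f_t$ on the complex disc $|\tau|<\tan(t'-t)$. Any certificate for a step that depends on $\tau$ only through $|\tau|$ yields analytic steps.

\begin{theorem}\label{average}
The algorithm {\bf Line} of Section~\ref{sec-line} follows a path \eqref{line} from a nondegenerate zero $\ze_0$. Its steps are analytic, and each point $x_i$ that it produces is an approximate zero of $f_{t_i}$ associated with $\ze_{t_i}$. On the random linear homotopy its number of steps satisfies
\[
\E\,k\le C\nu\log^2n,
\]
and the expected number of Newton iterations is at most $C\nu\log^2n\,\log\log N$.
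\end{theorem}

\begin{theorem}\label{analytic}
Let $k^*$ be the least number of steps in a subdivision of the random linear homotopy into analytic steps. Then $c\nu\le\E\,k^*\le C\nu$.
\end{theorem}

The last theorem concerns Smale's 17th problem. We count exact arithmetic operations, comparisons, square roots and draws of Gaussian numbers.

\begin{theorem}\label{smale}
There is a randomized algorithm whose output, on input $f\in\Hd$, is always an approximate zero of $f$. For standard Gaussian $f$ it stops almost surely, and its expected cost is at most $C\nu N\log^4(nD)$.
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item The hypothesis on $x_0$ in Theorem~\ref{main} is weaker than the one in \cite{DMS}. Neither $t_{i+1}$ nor $x_{i+1}$ has to be computed exactly.
\item By \eqref{speed} below, Theorem~\ref{main} also gives $k\le1+25(D/\min d_i)^{1/2}\int\mu^2\|\dot f_t\|_{f_t}dt$. For equal degrees the factor in front of the integral is $25$, against $217D^{3/2}$ for the linear homotopies of B\"urgisser--Cucker \cite{BC}.
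\item A factor $\log^2n$ separates Theorems~\ref{average} and~\ref{analytic}, and we have not removed it. The lower bound of Theorem~\ref{analytic} applies to analytic steps only.
\end{itemize}
\end{remark}

Let us compare the last three theorems with earlier work. For the random linear homotopy, Beltr\'an--Pardo \cite{BP} obtained $O(D^{3/2}nN)$ steps on average. Armentano--Beltr\'an--B\"urgisser--Cucker--Shub \cite{ABBCS} lowered this to $O(D^{3/2}nN^{1/2})$ by using the condition length. Cucker--Erg\"ur--Tonelli-Cueto \cite{CET} replaced the Weyl norm by the sup norm and reached $O(n^3D\log D)$ steps, but that norm is expensive to compute beyond degree two. Lairez \cite{Lai} replaced lines by rigid paths. He obtained $O(n^4D^2)$ steps and the total cost $O(n^6D^4N)$, the first bound linear in $N$. B\"urgisser--Cucker--Lairez \cite{BCL} extended his method to structured systems. Theorems~\ref{average} and~\ref{smale} improve all the above bounds for dense Gaussian systems.

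Several ingredients come from elsewhere. Hauenstein--Liddell \cite{HL} control the step by higher derivatives instead of $\mu$. Lairez \cite{Lai} measures these derivatives in Frobenius norm, and he suggests that the approach of \cite{HL} might give results like his in the classical setting. Our certificate for a step is related to the Krawczyk tests of Guillemot--Lairez \cite{GL} and Lee \cite{Lee}. Validating the output of an uncertified run appears in \cite{BCL}. The distance to the nearest branch point guides the heuristic steps of Telen--Van Barel--Verschelde \cite{TVV}. The main new device in {\bf Line} is to measure derivatives on an ellipsoid whose axes are the inverse \emph{square roots} of the singular values of the Jacobian.

Section~\ref{sec-def} fixes the notation. Sections~\ref{sec-mu} and~\ref{sec-alpha} give the estimates for the condition number and for Newton's method with the exponent $1/2$. Theorems~\ref{main} and~\ref{sharp} are proved in Section~\ref{sec-hom}. Section~\ref{sec-line} describes {\bf Line}, Section~\ref{sec-av} proves Theorems~\ref{average} and~\ref{smale}, and Section~\ref{sec-an} proves Theorem~\ref{analytic}.

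\section{Context and definitions}\label{sec-def}

General references for this section are \cite{BCSS,Cond}. Points of $\PP(\C^{n+1})$ are represented by unit vectors unless we say otherwise.

\begin{definition}\leavevmode
\begin{enumerate}
\item For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ the Frobenius norm.
\item The Weyl norm $\|q\|$ of a form $q$ of degree $p$ on a Hermitian space is the Frobenius norm of its symmetric tensor. It is unitarily invariant, $|q(X)|\le\|q\|\|X\|^p$, and $\|q\circ M\|\le\|M\|^p\|q\|$ for linear $M$. For a vector of forms, $\|q\|^2=\sum\|q_i\|^2$. A standard Gaussian element of a Hermitian space has density proportional to $e^{-\|q\|^2}$.
\item $d_R$ is the angle between complex lines, in $\C^{n+1}$ or in $\Hd$, and $d_T=\tan d_R$. Thus $d_T(x,x+X)=\|X\|$ for $X\in x^\perp$.
\item Given $x$ and $h\in\Hd$, write $h(x+X)=\sum_{p\ge0}h^{[p]}(X)$ for $X\in x^\perp$, with $h^{[p]}$ homogeneous of degree $p$. Taking $x=(1,0,\dots,0)$ shows that
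\begin{equation}\label{weyl}
\|h_i\|^2=\sum_{p=0}^{d_i}\binom{d_i}p^{-1}\|h_i^{[p]}\|^2.
\end{equation}
\item $\Delta=\diag(d_i^{1/2})$ and $A(h,x)=\Delta^{-1}Dh(x)|_{x^\perp}$. By \eqref{weyl}, $\|A(h,x)\|_F\le\|h\|$. A zero $\ze$ of $h$ is nondegenerate if $A(h,\ze)$ is invertible.
\item $\mu(h,x)=\|h\|\,\|A(h,x)^{-1}\|\in[1,\infty]$ and $\beta_0(h,x)=\|Dh(x)|_{x^\perp}^{-1}h(x)\|$.
\item $N_h(x)=x-Dh(x)|_{x^\perp}^{-1}h(x)$. The point $x$ is an \emph{approximate zero} of $h$ associated with the zero $\ze$ if all its iterates exist and $d_T(N_h^m(x),\ze)\le2^{1-2^m}d_T(x,\ze)<\infty$ for $m\ge0$.
\item $\|\dot f\|_f$ is the norm of the component of $\dot f$ orthogonal to $f$, divided by $\|f\|$, and $\|\dot\ze\|_\ze$ is defined likewise. Differentiating $f_t(\ze_t)=0$ gives
\begin{equation}\label{speed}
\|\dot\ze_t\|_{\ze_t}\le(\min d_i)^{-1/2}\mu(f_t,\ze_t)\|\dot f_t\|_{f_t}.
\end{equation}
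\item Given $x$ and $y$ at distance $\theta$, choose the phase of $y$ so that $y=x\cos\theta+w\sin\theta$ with $w\in x^\perp$ a unit vector. Let $U_s$ be the unitary group whose generator sends $x$ to $w$, sends $w$ to $-x$, and vanishes on $\{x,w\}^\perp$. We call $U_\theta$ the \emph{rotation from $x$ to $y$}. The eigenvalues of the unitary map $h\mapsto h\circ U_\theta$ are of the form $e^{im\theta}$ with $|m|\le D$. Hence
\begin{equation}\label{rot}
\|h\circ U_\theta-h\|\le D\theta\|h\|.
\end{equation}
\item $\kappa(u)=e^{u^2/2}/\sqrt2$. One has $\kappa(1/7)<0.72$ and $\kappa(1/2)<0.81$.
\end{enumerate}
\end{definition}

\section{Variation of the condition number}\label{sec-mu}

The classical factor $D^{3/2}$ comes from bounding the derivatives of $f$ in all directions of $\C^{n+1}$. Newton's method only uses the directions in $x^\perp$. There, by \eqref{weyl}, the Taylor coefficient of order $p$ has size $\binom dp^{1/2}$ rather than $\binom dp$. This section draws two consequences.

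\begin{theorem}\label{var}
For all nonzero systems $f,g$ and all points $x,y$,
\[
\left|\frac1{\mu(f,x)}-\frac1{\mu(g,y)}\right|\le d_R(f,g)+\sqrt{3D}\,d_R(x,y).
\]
\end{theorem}

\begin{proof}
Scale so that $\|f\|=\|g\|=1$ and $\|f-g\|\le d_R(f,g)$. Then $1/\mu$ is the least singular value of $A$, which is a $1$-Lipschitz function of $A$. Since $\|A(f,y)-A(g,y)\|\le\|f-g\|$, we may assume $g=f$.

Let $U_\theta$ be the rotation from $x$ to $y$. The operator $A_s=A(f\circ U_s,x)$ has the singular values of $A(f,U_sx)$. Fix $s$, put $h=f\circ U_s$, and take a unit vector $V\in x^\perp$. By Euler's identity, the $i$-th coordinate of $\Delta\frac{d}{ds}A_sV$ is
\[
D^2h_i(x)(w,V)-\langle V,w\rangle\,d_ih_i(x).
\]
By \eqref{weyl} and Cauchy--Schwarz, its modulus is at most
\[
2\|h_i^{[2]}\|+d_i|h_i^{[0]}|\le\left(4\binom{d_i}2+d_i^2\right)^{1/2}\|h_i\|\le\sqrt3\,d_i\|h_i\|.
\]
So $\|\frac d{ds}A_s\|\le\sqrt{3D}$, and we integrate over $[0,\theta]$.
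\end{proof}

\begin{lemma}\label{rem}
Let $\|h\|=1$, $X\in x^\perp$ and $Q_h(X)=\sum_{p\ge2}h^{[p]}(X)$. Then
\[
\|\Delta^{-1}Q_h(X)\|\le\kappa(D^{1/2}\|X\|)\,D^{1/2}\|X\|^2.
\]
\end{lemma}

\begin{proof}
Put $z=\|X\|$. We have $\binom dp\le\frac{d^2}2\frac{d^{p-2}}{(p-2)!}$ for $p\ge2$. So \eqref{weyl} and Cauchy--Schwarz give
\[
|Q_{h}(X)_i|^2\le\|h_i\|^2\sum_{p\ge2}\binom{d_i}pz^{2p}\le\|h_i\|^2\,\frac{d_i^2}2z^4e^{d_iz^2}.
\]
Divide by $d_i$ and sum over $i$.
\end{proof}

\section{Alpha theory with the exponent one half}\label{sec-alpha}

\begin{theorem}\label{alpha}\leavevmode
\begin{enumerate}
\item If $\ze$ is a nondegenerate zero of $f$ and $D^{1/2}\mu(f,\ze)d_T(x,\ze)\le1/4$, then $x$ is an approximate zero of $f$ associated with $\ze$.
\item If $D^{1/2}\mu(f,x)\beta_0(f,x)\le1/50$, then $f$ has a zero $\ze$ with
\begin{equation}\label{inv}
D^{1/2}\mu(f,x)\,d_T(x,\ze)\le1/40.
\end{equation}
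\item A zero $\ze$ satisfying \eqref{inv} is nondegenerate, and $x$ is an approximate zero associated with it.
\end{enumerate}
\end{theorem}

In such inequalities $\mu$ is understood to be finite. We first estimate one iteration.

\begin{lemma}\label{newton}
Let $f(\ze)=0$, $z=d_T(x,\ze)$ and $u=D^{1/2}\mu(f,x)z\le1/2$. Then
\[
d_T(N_f(x),\ze)\le\kappa(u)uz\qquad\text{and}\qquad\beta_0(f,x)\le3z/2.
\]
\end{lemma}

\begin{proof}
Let $\|f\|=1$ and represent $\ze$ by $x+Z$ with $Z\in x^\perp$. From $0=f(x)+Df(x)Z+Q_f(Z)$ we get $N_f(x)=x+Z+E$, where $E=A(f,x)^{-1}\Delta^{-1}Q_f(Z)\in x^\perp$. Since $D^{1/2}z\le u$, Lemma~\ref{rem} gives $\|E\|\le\kappa(u)uz\le z/2$. This bounds $\beta_0=\|Z+E\|$. Moreover
\[
d_T(x+Z+E,x+Z)\le\frac{\|E\|\sqrt{1+z^2}}{1+z^2-\|E\|z}\le\frac{\|E\|\sqrt{1+z^2}}{1+z^2/2}\le\|E\|.\qedhere
\]
\end{proof}

\subsection*{Proof of Theorem~\ref{alpha}}
(1) Put $\omega(x)=D^{1/2}\mu(f,\ze)d_T(x,\ze)$. If $\omega(x)\le1/4$, Theorem~\ref{var} gives $\mu(f,x)\le\mu(f,\ze)/(1-\sqrt3/4)\le2\mu(f,\ze)$. So Lemma~\ref{newton} applies with $u\le2\omega(x)$, and $2\omega(N_f(x))\le(2\omega(x))^2$. By induction, $\omega(N_f^m(x))\le2^{1-2^m}\omega(x)$.

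(2) Let $\|f\|=1$. The map $Z\mapsto-Df(x)|_{x^\perp}^{-1}(f(x)+Q_f(Z))$ sends the ball $D^{1/2}\mu(f,x)\|Z\|\le1/40$ of $x^\perp$ to itself, by Lemma~\ref{rem} and $1/50+0.72/40^2<1/40$. By Brouwer's theorem it has a fixed point $Z$, and $f(x+Z)=0$.

(3) Theorem~\ref{var} gives $\mu(f,\ze)\le\mu(f,x)/(1-\sqrt3/40)$, so (1) applies.\qed

\section{The homotopy}\label{sec-hom}

We study one step of {\bf Path}. All systems have norm one. Suppose that $(f_t,x,\ze_t)$ satisfies \eqref{inv}. Put $\mu=\mu(f_t,x)$, and let $\Phi$ be the function that the algorithm attaches to $(t,x)$. As long as the lifting exists, define
\[
v(s)=\mu\,d_R(f_t,f_s),\qquad u(s)=D^{1/2}\mu\,d_T(x,\ze_s),\qquad w(s)=v(s)+2u(s).
\]
Thus $w(t)\le1/20$. The computable function $\Phi$ is close to $w$.

\begin{lemma}\label{phi}
If $w(s)\le2/7$, then $|\Phi(s)-w(s)|\le0.4\,w(s)^2$.
\end{lemma}

\begin{proof}
Choose the phase of $f_s$ so that $\|f_s-f_t\|\le d_R(f_s,f_t)$. Represent $\ze_s$ by $x+Z$ with $Z\in x^\perp$, and put $A=A(f_t,x)$. Then
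\[
-A^{-1}\Delta^{-1}f_s(x)=Z+A^{-1}A(f_s-f_t,x)Z+A^{-1}\Delta^{-1}Q_{f_s}(Z).
\]
Take norms, multiply by $2D^{1/2}\mu$, and use Lemma~\ref{rem} with $u\le1/7$. This gives
\[
|\Phi-w|\le2uv+1.44u^2=2uw-2.56u^2\le w^2/2.56.\qedhere
\]
\end{proof}

In particular $\Phi(t)<1/5$. As $\Phi$ is continuous, the algorithm can find its next point $t'>t$. Let $x'$ be the approximation of $N_{f_{t'}}(x)$ that it chooses.

\begin{lemma}\label{step}
The lifting exists on $[t,t']$, and $w<2/7$ there. For $s\in[t,t']$, the point $x$ is an approximate zero of $f_s$ associated with $\ze_s$. The triple $(f_{t'},x',\ze_{t'})$ satisfies \eqref{inv}.
\end{lemma}

\begin{proof}
While $w(s)\le2/7$, Theorem~\ref{var} gives
\begin{equation}\label{mus}
\frac\mu{\mu(f_s,\ze_s)}\ge1-v-\sqrt3u\ge\frac57.
\end{equation}
Let $s^*$ be the supremum of the $s\le t'$ such that the lifting exists on $[t,s]$ with $w<2/7$. By \eqref{speed} and \eqref{mus}, $\ze_s$ tends to a nondegenerate zero of $f_{s^*}$ as $s\to s^*$. If $w(s^*)=2/7$, Lemma~\ref{phi} gives $\Phi(s^*)>0.253$, which is excluded. So $w(s^*)<2/7$, and the implicit function theorem forces $s^*=t'$.

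By \eqref{mus}, $D^{1/2}\mu(f_s,\ze_s)d_T(x,\ze_s)\le1/5$. Theorem~\ref{alpha}(1) gives the second assertion.

At $s=t'$ we have $D^{1/2}\mu(f_{t'},x)d_T(x,\ze_{t'})\le u/(1-v)\le1/7$. By Lemma~\ref{newton} and the choice of $x'$,
\[
D^{1/2}\mu\,d_R(x',\ze_{t'})\le\frac{0.72}{49}+\frac1{500}<0.0167.
\]
Theorem~\ref{var} and \eqref{mus} now give $\mu/\mu(f_{t'},x')\ge5/7-0.0167\sqrt3>0.68$. At this distance $d_T\le1.001\,d_R$, and $1.001\cdot0.0167/0.68<1/40$.
\end{proof}

\begin{lemma}\label{progress}
Let $\ell(s)=\int_t^s(\|\dot f_\sigma\|_{f_\sigma}+2D^{1/2}\|\dot\ze_\sigma\|_{\ze_\sigma})\,d\sigma$. If $\Phi(t')\ge1/5$, then
\[
\int_t^{t'}\mu(f_s,\ze_s)\,d\ell(s)\ge\frac3{25}.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{phi} gives $w(t')\ge0.186$. Since $d_T(x,\ze_{t'})\le1/(7\sqrt2)$, we have $d_R(x,\ze_{t'})\ge0.996\,d_T(x,\ze_{t'})$. By the triangle inequality,
\[
\mu\,\ell(t')\ge v(t')+2D^{1/2}\mu\big(d_R(x,\ze_{t'})-d_R(x,\ze_t)\big)\ge0.996\,w(t')-\frac1{20}\ge0.135.
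\]
By Theorem~\ref{var} and \eqref{inv}, $1/\mu(f_s,\ze_s)\le1.044/\mu+\ell(s)$. So the integral is at least $\log(1+0.135/1.044)>0.12$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Theorem~\ref{alpha} gives (1), and it gives \eqref{inv} for $i=0$. By Lemma~\ref{step} and induction, the lifting covers every step and \eqref{inv} holds for every $i$. Assertion (3) follows from that lemma and Theorem~\ref{alpha}(3). Lemma~\ref{progress} applies to every step that does not end at $b$. By Cauchy--Schwarz, the integral in (2), taken over the whole lifting, is at most $(1+4D)^{1/2}L<\infty$. So the algorithm stops, and the first bound holds. The second follows from $\frac{25}3(1+4D)^{1/2}\le18D^{1/2}$ for $D\ge2$.\qed

\subsection{Proof of Theorem~\ref{sharp}}
Say $d_1=D$. Fix a large number $T$, then a small $\eta>0$. Let $\ep$ decrease from $\eta^2$ to $\eta^2/T$ in
\[
f_\ep=\left(\tbinom D2^{1/2}z_0^{D-2}(z_1^2-\ep^2z_0^2),\ \eta z_0^{d_2-1}z_2,\ \dots,\ \eta z_0^{d_n-1}z_n\right),\qquad\ze_\ep=(1,\ep,0,\dots,0).
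\]
These systems form a line segment. Let $\eta\to0$ with $T$ fixed. Uniformly along the path, $\|f_\ep\|\to1$, $\|df_\ep/d\ep\|\to0$ and $\|d\ze_\ep/d\ep\|_{\ze_\ep}\to1$. One singular value of $A(f_\ep,\ze_\ep)$ is asymptotic to $\sqrt{2(D-1)}\,\ep$, and the others are of order $\eta\gg\ep$. Therefore
\begin{equation}\label{Llim}
L\longrightarrow\frac{\log T}{\sqrt{2(D-1)}}.
\end{equation}

Let $x=(1,y,0,\dots,0)$ with $\ep\le y\le\eta^2$. The Newton correction is a multiple of $(-y,1,0,\dots,0)$. Computing it, we find that $N_{f_\ep}(x)$ is proportional to $(1,y',0,\dots,0)$, where
\[
y'-\ep=\vartheta\,\frac{(y-\ep)^2}{2y},\qquad\vartheta=1-\frac{(D-1)(y+\ep)^2}{2-(D-3)y^2+(D-1)\ep^2}.
\]
For small $\eta$ we have $0.99\le\vartheta\le1$, and so
\begin{equation}\label{half}
0\le y'-\ep\le\frac{y-\ep}2,\qquad y'\ge0.99\,\frac{y^2+\ep^2}{2y}\ge0.495\,y.
\end{equation}
Since $\ep$ decreases along the path, \eqref{half} applies at every step of \eqref{scheme}. The coordinate $y$ of $x_k$ thus satisfies $y\ge0.495^k\eta^2$.

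Now put $\ep=\eta^2/T$, and suppose that $x_k$ is an approximate zero of $f_\ep$. By \eqref{half}, the associated zero is $\ze_\ep$. We have $d_T(x_k,\ze_\ep)=(y-\ep)/(1+y\ep)$, so the second iterate $y''\le y$ must satisfy $y''-\ep\le(y-\ep)/8$. As $y''\ge0.245\,y$, this forces $y\le8\ep$. Hence $k\ge\log(T/8)/0.704$. Since $\sqrt2/0.704>2$, the theorem follows from \eqref{Llim}.\qed

\section{Long steps along a line}\label{sec-line}

In this section $(f_t)$ is any path of the form \eqref{line}. Put $\rho=1+\|f\|+\|g\|$, which bounds $\|f_t\|$ and $\|\dot f_t\|$, and
\[
K(t,x)=100D\rho\left(1+n\|A(f_t,x)^{-1}\|_F\right).
\]
We call $x$ \emph{accurate} at $t$ if $K(t,x)<\infty$ and $d_T(x,\ze_t)\le K(t,x)^{-2}$. An accurate point satisfies \eqref{inv}, so it is an approximate zero associated with $\ze_t$.

\begin{definition}\label{frame}
Let $A=A(f_t,x)$ be invertible. A \emph{frame} at $(t,x)$ is an $n\times n$ matrix $G$ with
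\[
\tfrac12(AA^*)^{-1/2}\le G^*G\le2(AA^*)^{-1/2}.
\]
Given a frame, put $P=(GA)^{-1}:\C^n\to x^\perp$ and $a_p(h)=\|G\Delta^{-1}h^{[p]}\circ P\|$. Then define
\begin{gather*}
\Gamma_0=16D^{1/2}\|G\|_F,\qquad\Gamma=\Gamma_0+\sum_{p\ge2}a_p(f_t)\Gamma_0^{2-p},\\
\Theta=a_0(\dot f_t)\,\Gamma+\sum_{p\ge1}a_p(\dot f_t)\Gamma_0^{1-p}.
\end{gather*}
\end{definition}

The singular value decomposition of $A$ and \eqref{weyl} give, respectively,
\begin{equation}\label{crude}
PP^*\le2(A^*A)^{-1/2},\qquad a_p(h)\le\|G\|\,(D^{1/2}\|P\|)^p\|h\|.
\end{equation}
Write $\delta_j=2^{-j}\pi/2$. An integer $j\ge1$ is \emph{admissible} at $t$ if $t$ is a multiple of $\delta_j$.

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
{\sc Algorithm} {\bf Line}

{\sc Input:} $f$, $g$ and a nondegenerate zero $\ze_0$ of $g$.

{\sc Output:} the successive values $(t_i,x_i)$ of $(t,x)$.

\smallskip
$t\leftarrow0$; $x\leftarrow\ze_0$.

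{\bf Repeat}
\begin{itemize}
\item[] Compute a frame at $(t,x)$ and the number $\Theta$.
\item[] {\bf Find} the least $j$ admissible at $t$ with $2^j\ge300\,\Theta$. Put $t'=t+\delta_j$.
\item[] From $y_0=x$, iterate $y_{m+1}=y_m-Df_{t'}(y_m)|_{x^\perp}^{-1}f_{t'}(y_m)$ until $2^{2^m}\ge K(t',y_m/\|y_m\|)^2$.
\item[] $t\leftarrow t'$; $x\leftarrow y_m/\|y_m\|$.
\end{itemize}
{\bf Until} $t=\pi/2$.
\end{minipage}}
\medskip

\begin{proposition}\label{long}
Let $x$ be accurate at $t$, let $j\ge1$ satisfy $2^j\ge300\,\Theta$, and put $t'=t+\delta_j$. Then the lifting extends to $[t,t']$ and the step is analytic. The inner iteration stops with $m\le3+\log_2\log_2K(t',\ze_{t'})$, at a point that is accurate at $t'$.
\end{proposition}

We need to compare the data at $x$ with the data at $\ze_t$.

\begin{lemma}\label{compare}
Suppose that $d_R(x,\ze_t)\le K^{-2}$, where $K<\infty$ is either $K(t,x)$ or $K(t,\ze_t)$. Let $U$ be the rotation from $\ze_t$ to $x$, and put $A=A(f_t,\ze_t)$ and $A'=A(f_t\circ U,\ze_t)=A(f_t,x)U$. Then $K(t,x)\le2K(t,\ze_t)$ and
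\[
\tfrac12(AA^*)^{-1/2}\le(A'A'^*)^{-1/2}\le2(AA^*)^{-1/2},\qquad(A'^*A')^{-1/2}\le2(A^*A)^{-1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{rot}, $\|A'-A\|\le D\rho K^{-2}$, and one of $A,A'$ has an inverse of norm at most $K/(100D\rho)$. So $A^{-1}A'$, $A'A^{-1}$ and their inverses have norm at most $2$. This gives the bound on $K$. It also gives $\frac14AA^*\le A'A'^*\le4AA^*$, and the same for $A^*A$. Finally, $M\mapsto M^{-1/2}$ reverses the order of positive matrices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{long}]
Put $A=A(f_t,x)$, $s=\tr(AA^*)^{-1/2}\le n\|A^{-1}\|_F$ and $r=1/(12\Gamma)$. We have $s/2\le\|G\|_F^2\le2s$ and $\|P\|^2\le2s$, hence $D^{1/2}\|P\|\le\Gamma_0/8$. By \eqref{crude},
\[
\Gamma\|G\|\le32D^{1/2}s+\tfrac{32}7D\rho s^2\le16D\rho(1+s)^2.
\]
Represent $\ze_t$ by $x+PX_0$. Since $x$ is accurate,
\[
\|X_0\|\le\|G\|\,\rho\,K(t,x)^{-2}\le1/(288\Gamma)=r/24.
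\]

For complex $\tau$ with $|\tau|\le2^{1-j}$, write
\[
G\Delta^{-1}(f_t+\tau\dot f_t)(x+PX)=X+E_\tau(X).
\]
The linear term coming from $f_t$ is exactly $X$. For $\|X\|\le r$, its terms of degree at least two have total norm at most $\Gamma r\|X\|=\|X\|/12$. Evaluating at $X_0$ then shows that its constant term has norm at most $\frac{13}{12}\|X_0\|\le r/12$. The terms coming from $\tau\dot f_t$ have total norm at most $12r|\tau|\Theta\le r/12$. Thus $\|E_\tau\|\le r/4$ on the ball of radius $r$. On the ball of radius $r/2$, Cauchy's inequalities give
\[
\|DE_\tau\|\le1/2,\qquad\|D^2E_\tau(V,V)\|\le2\|V\|^2/r.
\]
So $-E_\tau$ is a contraction of this ball. Its fixed point $X_\tau$ has norm at most $r/4$, is holomorphic in $\tau$, and gives a nondegenerate zero $x+PX_\tau$. At $\tau=0$ it is the point $X_0$ above. Since $\tan\delta_j\le2^{1-j}$, the first assertion follows.

Take $\tau=\tan\delta_j$. Then $y_m=x+PY_m$, where $Y_m$ are the Newton iterates of $X+E_\tau(X)$ starting from $0$. The errors $e_m=\|Y_m-X_\tau\|$ satisfy $e_0\le r/4$ and $e_{m+1}\le2e_m^2/r$, so $e_m\le2^{-2^m}r/2$. As $\|P\|r\le1/96$, we get $d_T(y_m,\ze_{t'})\le2^{-2^m}$. The stopping test therefore guarantees accuracy. By Lemma~\ref{compare}, the test is passed once $2^{2^m}\ge4K(t',\ze_{t'})^2$.
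\end{proof}

Next we bound $\Theta$ in terms of the exact zero. From now on $A=A(f_t,\ze_t)$, $B=(AA^*)^{-1/2}$, and
\begin{equation}\label{defH}
\begin{gathered}
S=\sum_iB_{ii},\qquad S_-=\sum_iB_{ii}/d_i,\qquad S_+=\sum_id_iB_{ii},\\
H_t=(DSS_-)^{1/2}+S(S_-S_+)^{1/2}.
\end{gathered}
\end{equation}
Let $b_p$ be the seminorms $a_p$ of the frame $G_0=B^{1/2}$ at $(t,\ze_t)$, and let $P_0=(G_0A)^{-1}$. Then $P_0P_0^*=(A^*A)^{-1/2}$ and $\|G_0\|_F^2=\|P_0\|_F^2=S$. Put
\[
\sigma_0=S_-^{1/2},\qquad\sigma_p=S(DS)^{(p-1)/2}\quad(p\ge1),\qquad\sigma'_p=SS_+^{1/2}(DS)^{(p-2)/2}\quad(p\ge2),
\]
\[
W_t=1+\sum_{p\ge0}2^{-p}\frac{b_p(\dot f_t)}{\sigma_p}+\sum_{p\ge2}2^{-p}\frac{b_p(f_t)}{\sigma'_p}.
\]

\begin{lemma}\label{theta}
If $x$ is accurate at $t$, then every frame at $(t,x)$ satisfies $B/4\le G^*G\le4B$ and $\Theta\le128\,W_t^2H_t$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{compare}. With \eqref{crude}, that lemma also shows that $G=M_1G_0$ and $U^{-1}P=P_0M_2$ with $\|M_1\|,\|M_2\|\le2$. Let $h$ be $f_t$ or $\dot f_t$. By \eqref{rot}, $\|h\circ U-h\|\le1/D$, so by \eqref{crude}
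\[
a_p(h)\le2^{p+1}b_p(h\circ U)\le2^{p+1}\left(b_p(h)+S^{(p+1)/2}D^{(p-2)/2}\right).
\]
Since $S_-\ge S/D$ and $S_+\ge S$, the last term in the bracket is at most $\sigma_p$, and at most $\sigma_p'$ if $p\ge2$. Hence
\[
a_p(\dot f_t)\le2\cdot4^pW_t\sigma_p,\qquad a_p(f_t)\le2\cdot4^pW_t\sigma'_p.
\]
Also $8(DS)^{1/2}\le\Gamma_0\le32(DS)^{1/2}$. Summing two geometric series gives
\[
\Theta\le2W_tS_-^{1/2}\left(32(DS)^{1/2}+64W_tSS_+^{1/2}\right)+16W_tS.
\]
We conclude with $S\le(DSS_-)^{1/2}$.
\end{proof}

\section{The average complexity}\label{sec-av}

From now on $(f_t)$ is the random linear homotopy and all $d_i\ge2$. The constants $c,C$ may change from line to line, and $\|\cdot\|_q$ is the $L^q$ norm of a random variable. We use the following consequence of the coarea formula, due to Beltr\'an--Pardo \cite{BP}; see also \cite[Chapters 17 and 18]{Cond}.

\begin{proposition}\label{law}
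Let $h\in\Hd$ be standard Gaussian and let $\ze$ be a uniformly chosen zero of $h$. Conditionally on $\ze$, the operator $A=A(h,\ze)$ and the forms $h_i^{[p]}$, $2\le p\le d_i$, are independent. The forms $\binom{d_i}p^{-1/2}h_i^{[p]}$ are standard Gaussian, and $A$ has density proportional to $|\det A|^2e^{-\|A\|_F^2}$. In particular $AA^*$ has the law of $MM^*$, where $M$ is a standard Gaussian $n\times(n+1)$ matrix.
\end{proposition}

For fixed $t$, the systems $f_t$ and $\dot f_t$ are independent and standard Gaussian. Almost surely the path avoids the discriminant, so continuation is a bijection from the zeros of $g$ to those of $f_t$. Hence the law of $(f_t,\dot f_t,\ze_t)$ does not depend on $t$. The pair $(f_t,\ze_t)$ is as in Proposition~\ref{law}, and $\dot f_t$ is independent of it.

We also recall a fact about a standard Gaussian $(n-m)\times(n+1)$ matrix $M'$. The number $1/((M'M'^*)^{-1})_{ii}$ is the squared distance from the $i$-th row to the span of the others. It therefore has the Gamma law of shape $m+2$, and its inverse has mean $1/(m+1)$. In particular, the numbers $c_i=\|A^{-1}e_i\|^2=((AA^*)^{-1})_{ii}$ satisfy
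\begin{equation}\label{ci}
\E\,c_i=1,\qquad\E\,c_i^{-1}=2,\qquad\E\,c_i^{3/2}=\sqrt\pi.
\end{equation}

\begin{lemma}\label{moments}
One has $\E H_t\le C\nu\log^2n$, $\E H_t^{3/2}\le(nD)^C$, and $\E(e^{cW_t^2}\mid\ze_t,A)\le2$.
\end{lemma}

\begin{proof}
We start with a weak form of Szarek's estimates \cite{Sza}. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $MM^*$. Fix $l$, and let $M'$ be $M$ without its last $m=\lfloor l/2\rfloor$ rows. By interlacing, $M'M'^*$ has at least $l-m$ eigenvalues not exceeding $\lambda_l$. So
\[
\E\lambda_l^{-1}\le\frac{\E\tr(M'M'^*)^{-1}}{l-m}\le\frac n{(l-m)(m+1)}\le\frac{4n}{l^2}.
\]
As $S$ has the law of $\sum\lambda_l^{-1/2}$, Minkowski's inequality gives $\|S\|_2\le2\sqrt n(1+\log n)$.

The law of $B$ is invariant under permutations of the coordinates. So $\E B_{ii}=\E S/n$ and $\E(SB_{ii})=\E S^2/n$. By Cauchy--Schwarz and $D\le\sum d_i$,
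\[
\E H_t\le(D\,\E S\,\E S_-)^{1/2}+\big(\E(SS_-)\,\E(SS_+)\big)^{1/2}\le\frac\nu{\sqrt n}\E S+\frac\nu n\E S^2\le C\nu\log^2n.
\]
The second bound follows from $H_t\le D^{1/2}(S+S^2)$, $S^2\le n\sum c_i$ and \eqref{ci}.

Now condition on $\ze_t$ and $A$. For a standard Gaussian form $q$ of degree $p$, the number $\E\|q\circ P_0\|^2$ is the squared Frobenius norm of the $p$-th symmetric power of $P_0$. It is thus at most $\|P_0\|_F^{2p}=S^p$. Let $h=\dot f_t$, or let $h=f_t$ and $p\ge2$. The components of $h^{[p]}$ are independent and centered, so
\[
\E\,b_p(h)^2\le S^p\sum_iB_{ii}\,d_i^{-1}\binom{d_i}p\le S^p\sum_iB_{ii}\,d_i^{p-1}.
\]
This is at most $\sigma_p^2$, and at most $\sigma_p'^2$ if $p\ge2$. Each quotient in $W_t$ is therefore the norm of a centered Gaussian vector with second moment at most $1$. Its $L^q$ norm is at most $C\sqrt q$ for all $q\ge1$. The same then holds for $W_t$, which gives the last bound.
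\end{proof}

Because the steps are dyadic, they can be counted at deterministic times. The argument is close in spirit to continuous amortization \cite{BKY}. Let $(\Xi_t)$ be nonnegative random variables with the same law as some $\Xi$. Call an interval $[t,t+\delta_j]\subset[0,\pi/2]$, with $j$ admissible at $t$, \emph{heavy} if $2^j<\Xi_t$, and call $j$ its level. Define
\[
\bar k=2+2\,\#\{\text{heavy intervals}\},\qquad\Lambda=J+\max_{t\in\delta_J\mathbb Z\cap[0,\pi/2]}\log K(t,\ze_t),
\]
where $J\ge1$ is the least integer exceeding all levels of heavy intervals.

\begin{lemma}\label{dyadic}\leavevmode
\begin{enumerate}
\item Suppose that at each $t_i$ a run takes the step $\delta_j$, where $j$ is the least admissible integer with $2^j\ge\xi_i$, and that $\xi_i\le\Xi_{t_i}$. Then it makes at most $\bar k$ steps, all of level at most $J$. Moreover $\E\bar k\le2+4\E\,\Xi$.
\item If $\E\,\Xi^{3/2}\le(nD)^C$, then $\|\bar k\Lambda\|_{5/4}\le(nD)^C$ and
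\[
\E(\bar k\Lambda)\le C\log N\;\E\bar k,\qquad\E(\bar k\log\Lambda)\le C\log\log N\;\E\bar k.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each step is one half of a dyadic interval $I$. No step contains $I$, so the left end of $I$ is one of the $t_i$, and the step from there is shorter than $I$. Thus $I$ is heavy or is $[0,\pi/2]$. The expected number of heavy intervals is $\sum_{j\ge1}2^j\Prob(\Xi>2^j)\le2\E\,\Xi$.

(2) We have $\Prob(\Xi>2^j)\le(nD)^C2^{-3j/2}$. By Minkowski's inequality,
\[
\|\bar k\|_{4/3}\le2+2\sum_j2^j\Prob(\Xi>2^j)^{3/4}\le(nD)^C.
\]
A union bound gives $\Prob(J>j)\le(nD)^C2^{-j/2}$. Since $nD\le N$, \eqref{ci} gives $\E K(t,\ze_t)\le N^C$. So $K$ exceeds $4^j$ at some multiple of $\delta_j$ with probability at most $N^C2^{-j}$. Hence $\Prob(\Lambda>3j)\le N^C2^{-j/2}$.

It follows that $\|\Lambda\|_{20}\le C\log N\le CnD$, and H\"older's inequality bounds $\|\bar k\Lambda\|_{5/4}$. It also follows that for $\Lambda_0$ a large enough multiple of $\log N$,
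\[
\E(\bar k\Lambda\one_{\Lambda>\Lambda_0})\le\|\bar k\|_{4/3}\,\|\Lambda\one_{\Lambda>\Lambda_0}\|_4\le1.
\]
Splitting at $\Lambda_0$ gives the last two bounds.
\end{proof}

\subsection{Proof of Theorem~\ref{average}}
The starting point is accurate. By Proposition~\ref{long} and induction, all $x_i$ are accurate and all steps are analytic. By Lemma~\ref{theta}, we may apply Lemma~\ref{dyadic} with
\begin{equation}\label{Xi}
\Xi_t=300\cdot128\,W_t^2H_t.
\end{equation}
Lemma~\ref{moments} gives $\E\,\Xi\le C\nu\log^2n$ and $\E\,\Xi^{3/2}\le(nD)^C$. This bounds $\E k$. By Proposition~\ref{long} there are at most $C\bar k\log\Lambda$ Newton iterations, and Lemma~\ref{dyadic}(2) bounds their mean.\qed

\subsection{Proof of Theorem~\ref{smale}}
Computing $\Theta$ is the expensive part of {\bf Line}. We replace it by a cheap guess that is valid with high probability, and we keep {\bf Line} as a fallback.

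\smallskip\noindent{\bf 1. The starting pair.}
The variables $H_t$, $W_t$ and $K(t,\ze_t)$ are invariant under unitary changes of coordinates. So we may condition on $\ze_0=(1,0,\dots,0)$ without changing their joint law or the law of $f$. We then draw $g$ as in Proposition~\ref{law}, taking for $A$ the Cholesky factor of $MM^*$ times a Haar unitary matrix. This costs $O(N+n^3)$, which is $O(N)$ because $N\ge n^3/2$.

\smallskip\noindent{\bf 2. The cost of a step.}
A system and its Jacobian can be evaluated in $O(N)$ operations \cite[Proposition 16.32]{Cond}. So each inner iteration, with its test, costs $O(N)$. The values $\cos t'$ and $\sin t'$ cost $O(j)$, by the half-angle formulas.

To get a frame for $A'=A(f_t,x)$, iterate $Y\mapsto(Y+Y^{-1}A'A'^*)/2$ from $Y=\|A'\|_FI$. The iterates commute with $A'A'^*$, and the positive semidefinite matrix $Y(A'A'^*)^{-1/2}-I$ is at least halved each time. After $\lceil\log_2K(t,x)\rceil$ iterations, a Cholesky factorization $Y^{-1}=G^*G$ gives a frame. Apart from the computation of $\Theta$, a step therefore costs
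\begin{equation}\label{cost}
O(N\log\Lambda+n^3\Lambda).
\end{equation}
To compute $\Theta$, factor the matrix with columns $x$ and $P$ into $O(n^2)$ elementary matrices and substitute them one at a time. This costs $(nD)^CN$. By Lemma~\ref{dyadic}(2), the total cost $T$ of {\bf Line} satisfies $\|T\|_{5/4}\le(nD)^CN$.

\smallskip\noindent{\bf 3. The fast run.}
Define $\widetilde H$ by \eqref{defH} with $G^*G$ in place of $B$. At an accurate point, $H_t/16\le\widetilde H\le16H_t$ by Lemma~\ref{theta}. Let $\lambda=C_1\log(nD)$, with $C_1$ to be chosen. The \emph{fast run} is {\bf Line} with $300\,\Theta$ replaced by $16\lambda\widetilde H$. Its final point is accepted only if
\[
D^{1/2}\|f\|\,\|A(f,x)^{-1}\|_F\,\beta_0(f,x)\le1/50.
\]
An accepted point is an approximate zero by Theorem~\ref{alpha}. An accurate point is accepted by Lemma~\ref{newton}.

Let $\mathcal B$ be the event that $\lambda H_t\le2^j<\Xi_t$ for some $t<\pi/2$ and some $j$ admissible at $t$, with $\Xi_t$ as in \eqref{Xi}. These inequalities imply $W_t^2>c\lambda$. A union bound and Lemma~\ref{moments} give
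\[
\Prob(\mathcal B)\le\sum_j2^j\Prob(\Xi_0>2^j,\ W_0^2>c\lambda)\le2\E(\Xi_0\one_{W_0^2>c\lambda})\le(nD)^Ce^{-c\lambda}.
\]
Choose $C_1$ so large that $\E(T\one_{\mathcal B})\le\|T\|_{5/4}\Prob(\mathcal B)^{1/5}\le N$.

Outside $\mathcal B$, a fast step from an accurate point has $2^j\ge\lambda H_t$, hence $2^j\ge\Xi_t\ge300\,\Theta$. By Proposition~\ref{long}, all points of the fast run are then accurate, and the last one is accepted. Apply Lemma~\ref{dyadic} to the variables $256\lambda H_t$ and use \eqref{cost}. The cost $T'$ of the fast run satisfies
\[
\E(T'\one_{\mathcal B^c})\le C\lambda\nu\log^2n\,\big(N\log\log N+n^3\log N\big)\le C\nu N\log^4(nD),
\]
where we used $n^3/2\le N\le n2^{n+D}$.

\smallskip\noindent{\bf 4. The algorithm.}
Execute the fast run and {\bf Line} alternately, one operation at a time. Drop the fast run if it meets a singular matrix or if its final point is rejected. Return the first result. It is always an approximate zero, and the cost is $O(N+T'\one_{\mathcal B^c}+T\one_{\mathcal B})$.\qed

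\section{Analytic subdivisions}\label{sec-an}

Put $m_+=\sum d_i$ and $m_-=\sum1/d_i$, so that $\nu^2=m_+m_-$. Let $R_t$ be the radius of the largest disc $|\tau|<R_t$ on which $\ze_t$ extends to a holomorphic family $\ze(\tau)$ of zeros of $f_t+\tau\dot f_t$. Its law does not depend on $t$. We show that $R_t$ has order $1/\nu$. Near $\tau=0$, represent $\ze(\tau)$ by $\ze_t+Z_1\tau+Z_2\tau^2+\cdots$ with $Z_m\in\ze_t^\perp$.

\begin{lemma}\label{curv}
There is $c_0>0$ such that $\Prob(\|Z_2\|\le c_0\nu\,m_-^{1/2})\le1/8$.
\end{lemma}

\begin{proof}
We use two small-ball estimates. First, let $V$ be a complex Gaussian vector with any mean, whose covariance has trace $\sigma^2$. Diagonalizing the covariance gives $\E e^{-s\|V\|^2}\le1/(1+s\sigma^2)$, so $\Prob(\|V\|^2\le\ep\sigma^2)\le e\ep$. Second, for weights $\omega_i>0$ we have $(\sum\omega_i)^2\le\sum\omega_ic_i\sum\omega_i/c_i$. So \eqref{ci} gives $\Prob(\sum\omega_ic_i\le\ep\sum\omega_i)\le2\ep$.

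Expanding the equation in $\tau$, we find
\[
Z_1=-A^{-1}\Delta^{-1}\dot f_t^{[0]},\qquad Z_2=-A^{-1}\Delta^{-1}\left(f_t^{[2]}(Z_1)+\dot f_t^{[1]}(Z_1)\right).
\]
Given $\ze_t$ and $A$, the vector $Z_1$ is Gaussian with $\sigma^2=\sum c_i/d_i$. Given also $\dot f_t$, the vector $Z_2$ is Gaussian with
\[
\sigma^2=\|Z_1\|^4\sum c_i\frac{d_i-1}2\ge\frac14\|Z_1\|^4\sum c_id_i.
\]
So with probability at least $1-(2e+4)\ep$ we have $\|Z_1\|^2>\ep^2m_-$ and $\|Z_2\|^2>\ep^2\|Z_1\|^4m_+/4$. Then $\|Z_2\|>\ep^3\nu m_-^{1/2}/2$. Take $\ep=1/80$.
\end{proof}

\begin{lemma}\label{cauchy}
If $4m_-r^2\le1$, then $\Prob\big(R_t>r\text{ and }\|Z_2\|>40\,m_-^{1/2}/r\big)\le1/8$.
\end{lemma}

\begin{proof}
When $R_t>r$, consider the Ahlfors--Shimizu characteristic
\[
\chi=\frac1\pi\int_{|\tau|<r}\log\frac r{|\tau|}\;\|\ze'(\tau)\|^2_{\ze(\tau)}\,d\mathrm{Area}(\tau).
\]
Fix $\tau$. The systems $h=(f_t+\tau\dot f_t)/\sqrt{1+|\tau|^2}$ and $h'=(\dot f_t-\bar\tau f_t)/\sqrt{1+|\tau|^2}$ are independent and standard Gaussian. At $\ze=\ze(\tau)$ we have
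\[
\|\ze'\|_\ze=\frac{\|A(h,\ze)^{-1}\Delta^{-1}h'(\ze)\|}{1+|\tau|^2}.
\]
Almost surely, distinct zeros of $f_t$ that extend to the disc give distinct zeros of $h$. Averaging over all the zeros of $h$ and using \eqref{ci}, we get $\E(\one_{R_t>r}\|\ze'\|_\ze^2)\le m_-$. Hence $\E(\one_{R_t>r}\chi)\le m_-r^2/2$, and
\[
\Prob(R_t>r,\ \chi>4m_-r^2)\le1/8.
\]
It remains to prove that $r^2\|Z_2\|\le20\sqrt\chi$ when $R_t>r$ and $\chi\le1$.

Lift $\ze(\tau)$ to a holomorphic map $w(\tau)=\sum w_m\tau^m$ into $\C^{n+1}\setminus\{0\}$. After multiplication by the exponential of a holomorphic function, we have $\|w\|=1$ on $|\tau|=r$, and $w_0$ is a positive multiple of $\ze_t$. The Laplacian of $\log\|w\|$ is $2\|\ze'\|_\ze^2$, so Green's formula gives $w_0=e^{-\chi}\ze_t$. By Parseval's identity, $r^{2m}\|w_m\|^2\le1-e^{-2\chi}\le2\chi$ for $m\ge1$. Let $\Pi$ be the orthogonal projection on $\ze_t^\perp$. Expanding $\Pi w/\langle w,\ze_t\rangle$ gives
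\[
Z_2=e^\chi\,\Pi w_2-e^{2\chi}\langle w_1,\ze_t\rangle\,\Pi w_1.
\]
So $r^2\|Z_2\|\le e\sqrt{2\chi}+2e^2\chi\le20\sqrt\chi$.
\end{proof}

\begin{lemma}\label{branch}
For all $r>0$, $\Prob(R_t\le r)\le4\nu^2r^2$.
\end{lemma}

\begin{proof}
Let $\mathcal D=d_1\cdots d_n$. By Bertini's theorem, the zeros of the pencil spanned by $f$ and $g$ almost surely form a smooth irreducible curve in $\PP^1\times\PP^n$. It is cut out by $n$ equations of bidegrees $(1,d_i)$ and has degree $\mathcal D$ over $\PP^1$. By adjunction, its ramification divisor is the restriction of a class of bidegree $(n,m_+-n-1)$. The ramification indices $e_P$ therefore satisfy
\[
\sum_P(e_P-1)=\mathcal D\big(n+(m_+-n-1)m_-\big)\le2\mathcal D\nu^2.
\]
The law of $(f,g)$ is invariant under $U(2)$. So the part of this sum over $|\tau|\le r$ has mean at most $2\mathcal D\nu^2r^2$. If $R_t\le r$, then $\ze(\tau)$ tends to a ramification point $P$ along some radius of that disc. At most $e_P\le2(e_P-1)$ of the $\mathcal D$ zeros of $f_t$ reach a given $P$ in this way.
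\end{proof}

\subsection*{Proof of Theorem~\ref{analytic}}
Lemma~\ref{branch} gives $\E(1/R_t)\le4\nu$. A step $\delta_j$ from $t$ is analytic when $2^j\ge2/R_t$. So Lemma~\ref{dyadic}(1), with $\Xi_t=2/R_t$, gives the upper bound.

For the lower bound put $r=40/(c_0\nu)$. If $4m_-r^2>1$, then $m_+$ is bounded by a universal constant. So is $\nu\le m_+$, and $k^*\ge1$ suffices. Otherwise Lemmas~\ref{curv} and~\ref{cauchy} give $\Prob(R_t>r)\le1/4$ for every $t$.

Give the pencil the angular metric for which $g,f$ are orthonormal. Then $|\tau|<\tan\delta$ describes the disc of radius $\delta$ centered at $f_t$, and $t\mapsto f_t$ has unit speed. Consider an analytic step of length $\delta>2r$. For $s$ in its first half, the disc of radius $\delta/2$ centered at $f_s$ lies in the disc of the step, so $R_s>r$. Separating the short steps from the long ones gives
\[
\frac\pi2\le2rk^*+2\int_0^{\pi/2}\one_{R_s>r}\,ds.
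\]
Taking expectations, we obtain $\E k^*\ge\pi/(8r)=c\nu$.\qed

\end{document}
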